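\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mg}{\mathfrak{g}}
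\newcommand{\mk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ml}{\mathfrak{l}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ms}{\mathfrak{s}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mb}{\mathfrak{b}}
\newcommand{\mc}{\mathfrak{c}}
\newcommand{\mr}{\mathfrak{r}}
\newcommand{\mv}{\mathfrak{v}}
\newcommand{\uu}{\mathfrak{u}}

\begin{document}

\title[Totally Geodesic Foliations of Symmetric Spaces]{The Totally Geodesic Riemannian Foliations of a Symmetric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Riemannian foliations with totally geodesic leaves of all symmetric spaces. The classification is local and makes no assumption on rank, type or irreducibility. In an irreducible space, the only nontrivial examples are the coset foliations of compact Lie groups, the Hopf fibrations, two families of twistor fibrations, and three fibrations of $SU(2n+2)/Sp(n+1)$. In a product, these can be coupled only through Killing fields of constant length or through octonion multiplication on $S^7\times S^7$. In particular, every such foliation of an open subset of a simply connected symmetric space is locally the restriction of a global one, which is preserved by a transitive group of isometries. We also extend Munteanu and Tapp's characterization of good triples from compact Lie groups to all symmetric spaces.
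\end{abstract}

\maketitle

%------------------------------------------------------------
\section{Introduction}
Riemannian submersions from round spheres are completely understood. Escobales~\cite{Es1} and Ranjan~\cite{Ra1} showed that those with connected totally geodesic fibers are Hopf fibrations, and the assumption that the fibers are totally geodesic was removed in~\cite{GG},\cite{Wi}. Submersions from $\CP^n$ with totally geodesic fibers were treated in~\cite{Es2}.

In higher rank, attention has centered on compact Lie groups with bi-invariant metrics, for which Grove asked for a classification of all Riemannian submersions~\cite[Problem 5.4]{Gro}. Ranjan proved that a submersion from a simple group with connected totally geodesic fibers is a coset fibration if some fiber contains a maximal torus~\cite{Ra2}. As a step towards removing the last hypothesis, Munteanu and Tapp introduced good triples and characterized them in compact Lie groups~\cite{MT}. Using their theorem, Speran\c{c}a settled the totally geodesic case for all compact groups~\cite{Sp}. His result also covers foliations of open subsets, under a compactness hypothesis when the leaves have a Euclidean factor. He points out that no classification is known for symmetric spaces.

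The purpose of this paper is to give that classification. From now on, \emph{foliation} means Riemannian foliation with totally geodesic leaves. A foliation is \emph{trivial} if its dimension or codimension is zero. Irreducible symmetric spaces are understood to be non-flat.

\begin{theorem}\label{irred}
Let $M$ be a simply connected irreducible symmetric space, and let $\F$ be a nontrivial Riemannian foliation with totally geodesic leaves of a connected open subset of $M$. Up to an isometry of $M$, $\F$ is the restriction of one of the following, all of which are such foliations:
\begin{enumerate}
\item the foliation of a compact simple Lie group by the left cosets of a connected Lie subgroup;
\item a Hopf fibration $S^{2n+1}\ra\CP^n$, $S^{4n+3}\ra\HP^n$ or $S^{15}\ra S^8$;
\item the twistor fibration $\CP^{2n+1}\ra\HP^n$, $n\geq1$;
\item the twistor fibration $SO(2n+2)/U(n+1)\ra S^{2n}$, $n\geq 3$;
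\item the fibration $SU(2n+2)/Sp(n+1)=SU(2n+1)/Sp(n)\ra SU(2n+1)/H$, $n\geq2$, where $H$ is $Sp(n)\cdot U(1)$, $SU(2n)$ or $U(2n)$.
\end{enumerate}
\end{theorem}

In (5), the first fibration has circles as fibers, and the other two have bases $S^{4n+1}$ and $\CP^{2n}$. The examples themselves are known; for (4) and (5), see~\cite{Ke},\cite{KS}. What is new is that there are no others.

A foliation of a product need not be a product. To describe what can happen, we use the following table of \emph{blocks}. A block is a simply connected symmetric space together with a foliation $\mE$ and a Lie algebra $\mc$ of Killing fields of constant length.
\begin{center}
\smallskip
\begin{tabular}{lll}
space & leaves of $\mE$ & $\mc$\\ \hline
$\R^n$ & points & translations\\
compact simple group & points & left-invariant fields\\
$S^{2n+1}$ & points & $\mf{u}(1)$\\
$S^{4n+3}$ & points & $\mf{sp}(1)$\\
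$SU(2n+2)/Sp(n+1)$ & points, or fibers over $S^{4n+1}$ & $\mf{u}(1)$\\
$S^{15}$ & fibers over $S^8$ & $0$\\
$\CP^{2n+1}$ & fibers over $\HP^n$ & $0$\\
$SO(2n+2)/U(n+1)$ & fibers over $S^{2n}$ & $0$\\
$S^7\times S^7$ & fibers of $(x,y)\mapsto xy$ & $0$\\
any irreducible space & points, or a single leaf & $0$
\end{tabular}
\smallskip
\end{center}
Here $\mf{u}(1)$ and $\mf{sp}(1)$ generate the principal fibrations in (2) and (5), and $xy$ is the product of unit octonions. Each irreducible factor may be scaled arbitrarily.

\begin{theorem}\label{general}
Let $M$ be any simply connected symmetric space, and let $\F$ be a Riemannian foliation with totally geodesic leaves of a connected open subset of $M$. Then $M$ is isometric to a product of blocks $(N_j,\mE_j,\mc_j)$ in such a way that $T\F$ is spanned by $\bigoplus T\mE_j$ and a Lie subalgebra $\mv\subset\bigoplus\mc_j$. Conversely, every choice of blocks and of $\mv$ defines such a foliation.
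\end{theorem}

Being local, the theorem applies to every locally symmetric space. It has the following consequences, the second of which recovers the theorem of~\cite{Sp} and removes its compactness hypotheses.

\begin{cor}\label{homog}
In the setting of Theorem~\ref{general}, $\F$ extends to a foliation of $M$ which is preserved by a transitive group of isometries. If $M$ is a Lie group with a bi-invariant metric, then the extension is isometric to a coset foliation.
\end{cor}

Our starting point is the following notion from~\cite{MT}.

\begin{definition}
Given $X,V,\mA\in T_oM$, let $V(s)$ and $X(t)$ be the Jacobi fields along $\exp(sX)$ and $\exp(tV)$ with initial values $V$ and $X$, and with common initial derivative $\mA$. The triple $\{X,V,\mA\}$ is \emph{good} if the maps $(s,t)\mapsto\exp(tV(s))$ and $(s,t)\mapsto\exp(sX(t))$ coincide.
\end{definition}

The main theorem of~\cite{MT} is the case of compact Lie groups in the next statement.

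\begin{theorem}\label{good}
Let $M$ be a simply connected symmetric space with Cartan decomposition $\mg=\mk\oplus\pp$. A triple $\{X,V,\mA\}\subset\pp$ is good if and only if
$$\big[\ad_X^n(\mA-[X,V]),\,\ad_V^m(\mA+[X,V])\big]=0\quad\text{for all }n,m\geq0.$$
\end{theorem}

The classification uses only the case $n=m=0$, which is the identity $R(X,V)\mA=0$ of~\cite[Proposition 1.6]{MT}. By differentiating it, we show that in an irreducible space other than a sphere, the O'Neill tensor is parallel along the leaves. The transvections along every leaf then preserve the foliation, and this produces a transitive group of automorphisms. Besides standard structure theory, we quote three classical results, each stated where it is needed: the theorem of Escobales and Ranjan, Onishchik's list of transitive groups, and the Cartan--Schouten theorem. We do not use the results of~\cite{Sp}. Grove's problem for fibers which are not totally geodesic is not addressed here.

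%------------------------------------------------------------
\section{Good triples in a symmetric space}
In this section, we fix notation and prove Theorem~\ref{good}. Let $M$ be a simply connected symmetric space with base point $o$. Let $\mg=\mk\oplus\pp$ be the Lie algebra of its transvection group, and let $\sigma$ be the Cartan involution. Thus $\pp=T_oM$, and $\mk=[\pp,\pp]$ acts faithfully on $\pp$. We have $R(X,Y)Z=-[[X,Y],Z]$, and we write $R_VX=R(X,V)V=-\ad_V^2X$. The curvature operator is semidefinite on each de Rham factor, so $R_VX=0$ if and only if $[V,X]=0$.

\begin{proof}[Proof of Theorem~\ref{good}]
First consider any Lie group $G$, with the connection given by $\nabla_XY=\frac12[X,Y]$ on left-invariant fields. Let $x(t),v(s)\in\mg$ be the left translates of $X(t),V(s)$. The Jacobi equations and initial conditions read
$$x''+[V,x']=0,\quad v''+[X,v']=0,\quad x'(0)=\mA+\tfrac12[X,V],\quad v'(0)=\mA-\tfrac12[X,V].$$
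The triple is good when $e^{tV}e^{sx(t)}=e^{sX}e^{tv(s)}$ for all $s,t$. This holds exactly when there is a map $f:\R^2\ra G$ with $f^{-1}df=x(t)\,ds+v(s)\,dt$. By the Maurer--Cartan equation, such a map exists if and only if
$$\mu(s,t):=v'(s)-x'(t)+[x(t),v(s)]$$
vanishes. The equations above show that $\mu=0$ on both coordinate axes. So $\mu=0$ everywhere if and only if
$$\partial_s\partial_t\mu=\big[e^{-t\ad_V}x'(0),\,e^{-s\ad_X}v'(0)\big]=0.$$

Now write $M=G/K$ with $G$ simply connected. The Cartan map $gK\mapsto g\sigma(g)^{-1}$ is an immersion $M\ra G$ which sends geodesics to geodesics, so it is affine. Its derivative at $o$ is multiplication by $2$. It is injective near $o$, and the two maps in the definition of a good triple are analytic. Hence $\{X,V,\mA\}$ is good in $M$ if and only if $\{2X,2V,2\mA\}$ is good in $G$. Expanding the exponentials gives the theorem.
\end{proof}

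When $M$ is compact and irreducible, we extend the metric on $\pp$ to an inner product on $\mg$ which is invariant under $\ad(\mg)$ and $\sigma$. We will often use the following standard fact.

\begin{lem}\label{gen}
Let $\mf h$ be a proper subalgebra of a compact Lie algebra $\mg$. Assume that $\mg$ is simple, or that $\mg$ belongs to an irreducible symmetric space and $\sigma\mf h=\mf h$. Then $\mf h^\perp$ generates $\mg$. In particular, no nonzero element commutes with $\mf h^\perp$.
\end{lem}
\begin{proof}
The subalgebra generated by $\mf h^\perp$ is normalized by $\mf h$ and by $\mf h^\perp$, so it is a nonzero ideal. In the second case it is also $\sigma$-invariant.
\end{proof}

%------------------------------------------------------------
\section{The O'Neill tensor of a totally geodesic foliation}
In this section, we collect the local identities on which the classification rests. Let $\F$ be a foliation of a connected open set $\Omega\subset M$, with vertical and horizontal distributions $\V$ and $\Hor$. We use the same letters for their fibers at a point $o\in\Omega$, regarded as subspaces of $\pp$. Since the leaves are totally geodesic, $R_V$ and $R(V,W)$ preserve $\V$ and $\Hor$ for all $V,W\in\V$.

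For $V\in\V$, let $A^V$ be the skew-symmetric endomorphism of $\Hor$ such that $A^VX=\nabla_VX$ for basic horizontal fields $X$. Equivalently, $A^VX$ is the horizontal part of $\nabla_XV$. Along a leaf, $A$ is a one-form with values in the skew endomorphisms of the normal bundle. Its Levi-Civita derivative along the leaf will be denoted by
$$\Theta(V,W):=(\nabla_VA)^W\in\mf{so}(\Hor).$$

\begin{lem}\label{ident}
The following hold for all $V,W\in\V$ and $X\in\Hor$.
\begin{enumerate}
\item $(A^V)^2=-R_V|_\Hor$ and $\Theta(V,V)=0$.
\item $2\Theta(V,W)=R(V,W)|_\Hor+[A^V,A^W]$.
\item $\Theta(V,W)$ anticommutes with $A^V$, and $R_V\Theta(V,W)=\Theta(V,R_VW)$.
\item If $[V,W]=0$, then $\Theta(V,W)=0$ and $[A^V,A^W]=0$.
\item $[[V,X],A^VX]=0$ and $[[V,X],\Theta(V,W)X]=0$.
\end{enumerate}
\end{lem}

The first identity is central in~\cite{Ra2}. Under additional hypotheses, (4) is proved in~\cite{Sp}.

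\begin{proof}
A basic field is a Jacobi field along each vertical geodesic, so $\Theta(V,V)+(A^V)^2=-R_V$ on $\Hor$. The symmetric and skew parts of this equation give (1). In particular, $\Theta$ is alternating. Computing $R(V,W)X$ for a basic field $X$ now gives (2). Differentiating $(A^V)^2=-R_V$ in the direction $W$ gives the first half of (3).

Extend $V$ and $W$ as parallel fields along $\exp(tV)$, and write $a=A^V$ and $\theta=\Theta(V,W)$. Then $a'=0$, and (2) gives $\theta'=\frac12[a,\theta]=a\theta$. Since $\Theta$ is alternating, the Ricci identity for $A$ becomes
$$-a\theta=(\nabla^2_{V,W}A)^V-(\nabla^2_{W,V}A)^V=[R(V,W),a]+A^{R_VW}.$$
One more derivative gives $-a^2\theta=\Theta(V,R_VW)$, which completes (3).

If $[V,W]=0$, then $a^2\theta=0$ by (3), so $a\theta=\theta a=0$. By (2), $2\tr\theta^2=\tr(\theta[a,A^W])=0$. This proves (4).

The holonomy maps between nearby leaves are local isometries. So sliding the geodesic $\exp(tV)$ along the basic extension of $X$ sweeps out, for small $s$ and $t$, a surface whose coordinate curves are all geodesics; see~\cite[Section 3]{MT}. By analyticity, $\{X,V,A^VX\}$ is good. The case $n=m=0$ of Theorem~\ref{good} gives $R(V,X)A^VX=0$. This identity and its derivative in the direction $W$ are (5).
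\end{proof}

Polarizing the last identity in $X$, we obtain
\begin{equation}\label{key}
\big[\,[V,\ker\Theta(V,W)],\,\im\Theta(V,W)\,\big]=0.
\end{equation}

Let $D$ be the connection obtained by projecting $\nabla$ to $\V$ and to $\Hor$. For a vector $w=V+X$ with $V\in\V$ and $X\in\Hor$, the difference $\nabla_w-D_w$ is the skew endomorphism which interchanges $\V$ and $\Hor$ and sends $W\in\V$ to $A^WX$. By O'Neill's equations~\cite{ON}, for $Y,Y'\in\Hor$,
\begin{equation}\label{DA}
\lb(D_wA)^WY,Y'\rb=\lb\Theta(V,W)Y,Y'\rb+\lb R(X,W)Y,Y'\rb.
\end{equation}
This yields a local form of the uniqueness principle in~\cite{Es1} and~\cite[Proposition 4.1]{MT}.

\begin{lem}\label{unique}
$\F$ is real analytic, and is determined by the pair $(\V,A)$ at one point.
\end{lem}
\begin{proof}
Let $Q$ be the orthogonal projection onto $\V$. In a parallel frame along any curve, $R$ is constant. By Equation~\ref{DA} and Lemma~\ref{ident}(2), the derivative of $(Q,A)$ in this frame is a fixed polynomial in $Q$, $A$ and the velocity. Uniqueness follows, and solving this equation along radial geodesics shows that $Q$ is analytic.
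\end{proof}

%------------------------------------------------------------
\section{A criterion for constant curvature}
In this section, we prove an algebraic lemma which will single out the spheres. Its second half is a special case of the slice lemma of Berndt and Olmos~\cite{BO} when the rank is at least two; we give a direct argument.

\begin{lem}\label{sphere}
Let $M$ be compact and irreducible. Let $V,W\in\pp$ be orthonormal, and assume that $Z=[V,W]$ satisfies $[Z,V]=W$, $[Z,W]=-V$ and $\ad_Z^3=-\ad_Z$ on $\mg$. Let $P=[Z,\pp]$. If the centralizer $N_0$ of $[P,P]$ in $\pp$ is not abelian, then $M$ has constant curvature.
\end{lem}

\begin{proof}
Let $N$ be the kernel of $\ad_Z$ in $\pp$. Then $N$ and $P$ are the $(+1)$- and $(-1)$-eigenspaces in $\pp$ of the involutive automorphism $e^{\pi\ad_Z}$. So $[P,P]$ and $[N,N]$ preserve $P$ and $N$, while $[P,N]$ interchanges them. Since $Z\in[P,P]$, we have $N_0\subset N$.

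We first show that $N_0=N$. For $Y\in N_0$ and $T\in N$, the element $[Y,T]$ preserves $P$ and is orthogonal to $[P,P]$, so it annihilates $P$. Hence $[Y,[u,T]]=[u,[Y,T]]=0$ for all $u\in[P,P]$. The vectors $[u,T]$ span the orthogonal complement $N\ominus N_0$. Therefore $N_0$ commutes with $N\ominus N_0$, and $\mk_0:=[N_0,N_0]$ annihilates $\pp\ominus N_0$.

Let $N_1=[\mk_0,\pp]$, which is a nonzero subspace of $N_0$, and let $N_2=N\ominus N_1$. Then $P'=P\oplus N_2$ is the centralizer of $\mk_0$ in $\pp$. If $T\in N_0\ominus N_1$ and $Y\in N_0$, then $[[Y,T],T]=0$, so $[Y,T]=0$. Thus all of $N_2$ commutes with $N_0$. The space $[P',P']$ commutes with $\mk_0$, so it preserves $P'$ and $N_1$. In fact it annihilates $N_1$. This is clear for $[P,P]$ and $[N_2,N_2]$, and it holds for $[P,N_2]$ because this space sends $N$ into $P$.

Now consider $I=\{T\in P':[T,N_1]=0\}$. It is preserved by $[P',P']$ and annihilated by $[N_1,N_1]$. It is also annihilated by $[P',N_1]$, since $[[X,Y],T]=[[X,T],Y]=0$ for $X\in P'$, $Y\in N_1$ and $T\in I$. So $I$ is a proper $\mk$-invariant subspace, and $I=0$. As $N_2\subset I$, we conclude that $N=N_1=N_0$. That is,
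\begin{equation}\label{slice}
[[P,P],N]=0\quad\text{and}\quad[[N,N],P]=0.
\end{equation}

For $Y,Y'\in N$, the bilinear form $\lb[X,[X',Y]],Y'\rb$ on $P$ is therefore symmetric and $[P,P]$-invariant. Since $\ad_Z$ is invertible on $P$, the Lie triple system $P$ has no flat factor. Suppose that $X_1,X_2$ are nonzero vectors in different irreducible factors of $P$. By invariance, the forms vanish on $(X_1,X_2)$, so $\ad_{X_1}\ad_{X_2}$ vanishes on $N$. It also vanishes on $P$, hence on $\pp$. Its square $\ad_{X_1}(\ad_{X_1}\ad_{X_2})\ad_{X_2}$ then vanishes on $\mk$. Being symmetric, $\ad_{X_1}\ad_{X_2}$ vanishes on $\mg$. So $X_2$ commutes with $[X_1,\mg]$, the orthogonal complement of the centralizer of $X_1$. This contradicts Lemma~\ref{gen}.

Thus $P$ is irreducible, and Schur's lemma gives
$$[X,[X',Y]]=-\lb X,X'\rb R_VY\qquad(X,X'\in P,\ Y\in N).$$
The kernel of $R_V|_N$ therefore commutes with $P$. By Equation~\ref{slice} and the Jacobi identity, it is $\mk$-invariant, so it is zero. Since $V$ is conjugate to $Z$, the eigenvalues of $R_V$ are $0$ and $1$. Hence $R_V=1$ on $N$. For a unit vector $Y\in N$, the map $\ad_Y$ is now injective on $P$, and
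$$[[Z,X],Y]=[Z,[X,Y]]=[V,[W,[X,Y]]]-[W,[V,[X,Y]]]=\big[\lb V,X\rb W-\lb W,X\rb V,\,Y\big]$$
for all $X\in P$. So $P=[Z,P]=\spn\{V,W\}$, and $R_V=1$ on all of $V^\perp$. This means that $M$ has rank one and a single positive root, so it has constant curvature.
\end{proof}

%------------------------------------------------------------
\section{The O'Neill tensor is parallel along the leaves}
This section contains the main step of the classification:

\begin{prop}\label{parallel}
If $M$ is compact and irreducible and does not have constant curvature, then $\Theta=0$.
\end{prop}

Spheres must be excluded, since $\Theta\neq0$ for the Hopf fibrations with fibers $S^3$ and $S^7$.

We work at a point $o\in\Omega$. Let $\ms=\V\oplus[\V,\V]$ and $\mm=\ms^\perp$. Given a maximal abelian subspace $\ma\subset\V$ and $\lambda\in\ma^*$, let $\ms_\lambda\subset\ms^\C$ and $\mm_\lambda\subset\mm^\C$ be the subspaces on which $\ad_T=i\lambda(T)$ for all $T\in\ma$. Let $\V_\lambda\subset\V$ and $\Hor_\lambda\subset\Hor$ be the subspaces on which $R_T=\lambda(T)^2$ for all $T\in\ma$. By a \emph{root} we mean a restricted root of the leaf, that is, an $\alpha\neq0$ with $\ms_\alpha\neq0$. Let $T_\alpha\in\ma$ be the vector orthogonal to $\ker\alpha$ with $\alpha(T_\alpha)=1$. By Lemma~\ref{ident}(4),
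\begin{equation}\label{scale}
\Theta(\ma,\ma)=0\quad\text{and}\quad\Theta(T,W)=\alpha(T)\,\Theta(T_\alpha,W)\quad(T\in\ma,\ W\in\V_\alpha).
\end{equation}

\begin{lem}\label{roots}
Let $W\in\V_\alpha$, and let $Y$ be a nonzero vector in the image of $\Theta(T_\alpha,W)$. Then $Y=y+\bar y$ with $y\in\mm_\alpha$, and:
\begin{enumerate}
\item $[y,\mm_\lambda]=0$ for all $\lambda\notin\{0,\pm\alpha\}$;
\item $[y,\ms_\beta]=0$ for all roots $\beta\notin\{-\alpha,-2\alpha\}$;
\item every root other than $\pm\alpha,\pm2\alpha$ is orthogonal to $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $T\in\ma$ at which distinct weights of $\mg^\C$ take distinct values. By Equation~\ref{scale}, $\Theta(T,W)$ is a nonzero multiple of $\Theta(T_\alpha,W)$. By Lemma~\ref{ident}(3), its image lies in $\Hor_\alpha$, so $Y$ has the stated form.

Let $\lambda\notin\{0,\pm\alpha\}$ be a weight. Then $\Hor_\lambda\subset\ker\Theta(T,W)$, so by Equation~\ref{key}, $Y$ commutes with $[T,\Hor_\lambda]^\C=\{z+\sigma z:z\in\mm_\lambda\}$. The four terms of $[y+\bar y,z+\sigma z]$ have the distinct weights $\pm\alpha\pm\lambda$, so each vanishes. This proves (1).

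For $\beta$ as in (2), we have $[y,\ms_\beta]\subset\mm_{\alpha+\beta}$. The complex bilinear extension of the inner product pairs $\mm_{\alpha+\beta}$ nondegenerately with $\mm_{-\alpha-\beta}$, and the latter commutes with $y$ by (1). This proves (2).

Finally, if $\beta\notin\{\pm\alpha,\pm2\alpha\}$, then $y$ commutes with $[\ms_\beta,\ms_{-\beta}]$, which contains $T_\beta$. So $\alpha(T_\beta)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{parallel}]
Suppose that $\Theta(T,\cdot)\neq0$ for some $T\in\V$, and choose $\ma$ containing $T$. By Equation~\ref{scale}, there are a root $\alpha$ and a vector $W\in\V_\alpha$ with $\theta:=\Theta(T_\alpha,W)\neq0$. By Lemma~\ref{roots}(3),
$$\V'=\R T_\alpha\oplus\V_\alpha\oplus\V_{2\alpha}$$
is tangent to a rank one de Rham factor of the leaf. Scale the metric so that $V:=T_\alpha$ is a unit vector, and take $|W|=1$. The minimum sectional curvature of this factor is then $1$, and $Z=[V,W]$ satisfies $[Z,V]=W$ and $[Z,W]=-V$. So $V,W,Z$ span a copy of $\mf{so}(3)$. Let $E=\im\theta$, and let $Y=y+\bar y$ denote any nonzero vector in $E$. We verify the hypotheses of Lemma~\ref{sphere} in five steps.

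\emph{Step 1: $[Z,E]=0$.} We have $R_VW=W$ and $R_WV=V$, so $R_V=R_W=1$ on $E$ by Lemma~\ref{ident}(3). By Lemma~\ref{roots}(2), $y$ is annihilated by $W-iZ\in\ms_\alpha$. So it is a highest weight vector of a three-dimensional representation of $\mf{so}(3)$, and $(\ad_V^2+\ad_W^2+\ad_Z^2)Y=-2Y$. Hence $\ad_Z^2Y=0$.

\emph{Step 2: $\V_{2\alpha}=0$.} Every unit vector $V'\in\V'$ plays the role of $T_\alpha$ for some choice of $\ma$. Since conclusion (3) of Lemma~\ref{roots} fails for the root $2\alpha$, the map $\Theta(V',\cdot)$ vanishes on the $4$-eigenspace of $R_{V'}$ in $\V'$. Lemma~\ref{ident} therefore gives
\begin{equation}\label{cliff}
(A^{V'})^2\,\Theta(V',W')=-|V'|^2\,\Theta(V',W')\quad\text{for all }V',W'\in\V'.
\end{equation}
Suppose that $U\in\V_{2\alpha}$ is a unit vector. Then $\Theta(V,W+cU)=\theta$ for all $c$. So if $V'\in\spn\{V,W+cU\}$, then $A^{V'}$ anticommutes with $\theta$, preserves $E$, and has square $-|V'|^2$ on $E$ by Equation~\ref{cliff}. By continuity, this holds for all $V'\in\spn\{V,W,U\}$. Hence $A^V,A^W,A^U$ are anticommuting complex structures on $E$. By Step 1 and Lemma~\ref{ident}(2), $\theta=A^VA^W$ on $E$. So $A^U$ both commutes and anticommutes with $\theta$ on $E$, which is absurd.

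It follows that $\V'$ has constant curvature $1$. In particular, $R_V$ has only the eigenvalues $0$ and $1$ on $\V$, and $[Z,\V]=\spn\{V,W\}$.

\emph{Step 3: $\ad_Z^3=-\ad_Z$.} Let $\mg(t)\subset\mg^\C$ be the $it$-eigenspace of $\ad_V$. For $t\notin\{0,\pm1\}$, Step 2 gives $\mg(t)\subset\mm^\C$, so $[y,\mg(t)]=0$ by Lemma~\ref{roots}(1). The space $[y,\mg(1)]\subset\mg(2)$ then pairs trivially with $\mg(-2)$, so it vanishes as well. Thus $y\in\mg(1)$ commutes with every $\mg(t)$ with $t>0$. By the Poincar\'e--Birkhoff--Witt theorem, the ideal $\mf i$ generated by $y$ lies in $\bigoplus_{t\leq1}\mg(t)$. The spectrum of $\ad_V$ on an ideal is symmetric, and $\mg^\C=\mf i+\sigma\mf i$ by irreducibility. So $\mg(t)=0$ for $|t|>1$. The sum of the $\mg(t)$ with $t\in\mathbb Z$ is the complexification of a $\sigma$-invariant subalgebra whose orthogonal complement commutes with $Y$. By Lemma~\ref{gen}, only $t=0,\pm1$ occur. The claim follows since $Z$ is conjugate to $V$.

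\emph{Step 4: $E$ commutes with $[P,P]$, where $P=[Z,\pp]$.} By Step 1, $[Z,\Hor]\subset\Hor\ominus E=\ker\theta$. So $P\subset\spn\{V,W\}\oplus\ker\theta$. By Equation~\ref{key} and Step 1, $E$ commutes with $[V,P]$ and with $[W,P]$. It remains to see that these two spaces generate $[P,P]$.

By Step 3, $\mg$ is a sum of trivial and three-dimensional representations of $\mf{so}(3)$. Hence $P$ is a Lie triple system, and $P=P_1\oplus P_2$, where $(R_V,R_W)$ equals $(1,0)$ on $P_1$ and $(0,1)$ on $P_2$. If $X,X'\in P_1$, then $[X,X']=[[V,X],[V,X']]$, because $\mg(1)$ and $\mg(-1)$ are abelian. The same holds on $P_2$ with $W$ in place of $V$. If $X\in P_1$ and $X'\in P_2$, then $[X,X']=-[V,[V,[X,X']]]\in[V,P]$.

\emph{Step 5: $E$ is not abelian.} Let $Y'=A^VY\in E$, so that $A^VY'=-Y$. Applying the first identity of Lemma~\ref{ident}(5) to $Y$, $Y'$ and $Y+Y'$ gives
$$\ad_{Y'}\ad_YV=0\quad\text{and}\quad\ad_{Y'}^2V=\ad_Y^2V.$$
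If $[Y,Y']=0$, then $\ad_Y^4V=\ad_Y^2\ad_{Y'}^2V=0$, so $[Y,V]=0$. This contradicts $R_VY=Y$.

Lemma~\ref{sphere} now shows that $M$ has constant curvature, contrary to our hypothesis.
\end{proof}

%------------------------------------------------------------
\section{Transitive groups of automorphisms}
In this section, $M$ is compact and irreducible, and $\F$ is nontrivial. We identify $\mg$ with the Killing fields of $M$. Let $\ml\subset\mg$ be the subalgebra of those which preserve $\F$, and let $L$ be the corresponding connected group of isometries. Since $\F$ is analytic, a Killing field lies in $\ml$ as soon as it preserves $\F$ near one point. Notice that $\ml\neq\mg$, because $\V$ is not $\mk$-invariant. Define
$$\Hor^0=\{X\in\Hor:[\V,X]=0\}=\bigcap_{V\in\V}\ker A^V.$$

\begin{prop}\label{trans}
$L$ acts transitively on $M$, and $\F$ extends to an $L$-invariant foliation of $M$. If $M$ is not a sphere, then $\V\oplus\Hor^0\subset\ml$.
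\end{prop}

\begin{proof}
Assume first that $M$ is not a sphere. For $w\in\pp$, the isometries $e^{tw}$ induce parallel transport along $\exp(tw)$. So by Lemma~\ref{unique}, $w\in\ml$ whenever $(\V,A)$ is parallel along this geodesic. For $w\in\V$, this is the case by Proposition~\ref{parallel}. For $w\in\Hor^0$, we have $A^Vw=0$ and $R(w,V)=0$ for all $V\in\V$. So the parallel extension of $(\V,A)$ solves the differential equation in the proof of Lemma~\ref{unique}, and again $w\in\ml$.

The same reasoning applies at every point of $\Omega$. Let $X\in\Hor$ and $V\in\V$. The $D$-parallel extension of $V$ along $\exp(sX)$ has the form $de^{sX}(v(s))$, where $v(s)\in\pp$, $v(0)=V$ and $v'(0)=A^VX$. The infinitesimal transvection in the direction of this vertical vector is $\Ad_{e^{sX}}v(s)$, which therefore lies in $\ml$. Differentiating at $s=0$ gives
$$A^VX+[X,V]\in\ml.$$
So the projection of $\ml$ to $\pp$ contains $\V+\Hor^0+\sum_V\im A^V=\pp$, and the orbit $L\cdot o$ is open.

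Now let $M$ be a sphere. By Equation~\ref{DA}, $A$ is $D$-parallel along horizontal curves. Since every linear isometry between tangent spaces extends to $M$, $D$-parallel transport along such a curve defines a smooth path of isometries. These preserve $\F$ by Lemma~\ref{unique}. So $\Hor$ is tangent to the orbits of $L$ throughout $\Omega$, and hence so are brackets of horizontal fields. The vertical parts of these brackets span $\V$, because $A^V\neq0$ for all $V\neq0$. Again $L\cdot o$ is open.

An open orbit of an isometric action is all of $M$. Since $M$ is simply connected, the isotropy group $L_o$ is connected, so it preserves $\V$. Thus $\V$ extends to an $L$-invariant distribution, which equals $T\F$ near $o$. By homogeneity it defines a foliation of $M$, and by Lemma~\ref{unique} this foliation agrees with $\F$ on $\Omega$.
\end{proof}

We also need to know how $\ml$ lies relative to $\sigma$. Define
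$$\uu=\ml\cap\sigma\ml,\qquad\mb=\ml\ominus\uu,\qquad\mr=(\ml+\sigma\ml)^\perp.$$

\begin{lem}\label{decomp}
If $M$ is not a sphere, then $\mg=\uu\oplus\mb\oplus\sigma\mb\oplus\mr$ is an orthogonal decomposition. Moreover, $\mb\neq0$ and $[\mb,\sigma\mb]\subset\mr\subset\mk$.
\end{lem}

\begin{proof}
Consider the symmetric form $q(\xi,\eta)=\lb\sigma\xi,\eta\rb=\lb\xi,\eta\rb-2\lb\xi_\pp,\eta_\pp\rb$, and let $V\in\V$. Since $\V\subset\uu$, the space $\mb$ is $\ad_V$-invariant and orthogonal to $\V$. So the fields in $\mb$ are horizontal along $\exp(tV)$. As they preserve $\F$, their horizontal parts are basic, so their inner products are constant along this geodesic. This says that $\ad_V$ is skew for $q|_\mb$. It is also symmetric for $q$, since $\sigma V=-V$. Hence $q([\V,\mb],\mb)=0$.

If $\xi\in\mb$ commutes with $\V$, then $\xi_\pp\in\Hor^0\subset\ml$, so $\xi\in\uu$ and $\xi=0$. Therefore $[\V,\mb]=\mb$, and $\mb\perp\sigma\mb$.

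Since $\ml+\mk=\mg$, the $\sigma$-invariant space $\mr$ meets $\pp$ trivially, so $\mr\subset\mk$. If $\mb=0$, then $\ml$ is $\sigma$-invariant and so contains $\pp$, contradicting $\ml\neq\mg$. Finally, $[\mb,\sigma\mb]\subset[\ml,\ml^\perp]\subset\ml^\perp$, and likewise $[\mb,\sigma\mb]\subset(\sigma\ml)^\perp$.
\end{proof}

%------------------------------------------------------------
\section{The classification in an irreducible symmetric space}\label{S:irred}
In this section, we deduce Theorem~\ref{irred} with the help of two known results.

\begin{theorem}[Escobales~\cite{Es1}, Ranjan~\cite{Ra1}]\label{ER}
If a Riemannian submersion from a round sphere has connected totally geodesic fibers of positive dimension and codimension, then its fibers are congruent, as a family, to those of a Hopf fibration.
\end{theorem}

\begin{theorem}[Onishchik~\cite{On}; see also~\cite{Ke}]\label{Oni}
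Let $M$ be a simply connected compact irreducible symmetric space which is neither a sphere nor a Lie group. If $\ml\subset\mg$ is a proper subalgebra with $\ml+\mk=\mg$, then up to isometry $(M,\ml)$ is one of
\begin{gather*}
\big(\CP^{2n+1},\,\mf{sp}(n+1)\big),\qquad\big(SO(2n+2)/U(n+1),\,\mf{so}(2n+1)\big),\\
\big(SU(2n+2)/Sp(n+1),\,\mf{su}(2n+1)\text{ or }\mf{u}(2n+1)\big),\\
\big(SO(7)/(SO(2)\times SO(5)),\,\mg_2\big),\qquad\big(SO(8)/(SO(3)\times SO(5)),\,\mf{spin}(7)\big),
\end{gather*}
with $n$ in the ranges of Theorem~\ref{irred}.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{irred}]
If $M$ is noncompact, then $R_V\leq0$, so $A=0$ by Lemma~\ref{ident}(1). Then $\V$ is parallel, contradicting irreducibility. So $M$ is compact, and by Proposition~\ref{trans} we may assume that $\F$ is an $L$-invariant foliation of all of $M$. The group $L$ is closed, being the identity component of the group of isometries which preserve $\F$.

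\emph{Spheres.} The leaves are great spheres, so the stabilizer $H\subset L$ of a leaf is closed. The leaves are the fibers of a Riemannian submersion $M\ra L/H$, and Theorem~\ref{ER} applies. From now on $M$ is not a sphere.

\emph{Lie groups.} Here $\mg=\mg'\oplus\mg'$ with $\mg'$ simple, and $\sigma$ swaps the summands. Let $\ml_1,\ml_2\subset\mg'$ be the two projections of $\ml$, and suppose that both are proper. By Lemma~\ref{decomp}, $\ml^\perp=\sigma\mb\oplus\mr$, and an element $\xi\in\ml^\perp$ satisfies $\lb\sigma\xi,\xi\rb=0$ only if $\xi\in\sigma\mb$. Hence $\ml_1^\perp\oplus0$ and $0\oplus\ml_2^\perp$ lie in $\sigma\mb$, and so $\ml_2^\perp\oplus0\subset\mb$. It follows that
$$[\ml_2^\perp,\ml_1^\perp]\oplus0\subset\mk\cap(\mg'\oplus0)=0,$$
contradicting Lemma~\ref{gen}.

After applying the inversion map if necessary, we therefore have $\ml_1=\mg'$. Then $\ml\cap(\mg'\oplus0)$ is an ideal of $\mg'\oplus0$. If it were zero, $\ml$ would be the graph of an automorphism of $\mg'$. Every such automorphism has a nonzero fixed vector, so we would have $\ml\cap\mk\neq0$ and $\dim(\ml+\mk)<\dim\mg$. Thus $\ml\supset\mg'\oplus0$. So $\F$ is left-invariant, which means that it is a coset foliation.

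\emph{The two Grassmannians.} Here $\mg$ is simple and $\dim\ml^\perp=7$. If $\mr=0$, then $\mb$ commutes with $\ml^\perp=\sigma\mb$, contradicting Lemma~\ref{gen}. So $\mr\neq0$ and $1\leq\dim\mb\leq6$.

In $\mf{so}(8)$, the involution $\sigma$ is conjugation by a matrix of determinant $-1$, so it interchanges the two classes of spin subalgebras $\mf{spin}(7)$. By triality, the pair $(\ml,\sigma\ml)$ is equivalent to a pair $(\mf{spin}(7),\mf{so}(7))$. Since $Spin(7)$ is transitive on $S^7$, we get $\ml+\sigma\ml=\mg$, contradicting $\mr\neq0$.

If $\ml=\mg_2$, then $\uu=\mf{su}(3)$, as this is the only proper subalgebra of codimension at most $6$. So $\mb$ is an irreducible $\uu$-module of dimension $6$, and $\mr$ is spanned by one vector $\rho$, which commutes with $\uu$. The space $[\rho,\sigma\mb]$ is orthogonal to $\sigma\ml$ and to $\rho$, so it lies in $\mb$. It is nonzero, because $[\mb,\sigma\mb]\subset\R\rho$, so that otherwise $\sigma\mb$ would commute with $(\sigma\ml)^\perp=\mb\oplus\R\rho$. Hence $[\rho,\sigma\mb]=\mb$ and $[\rho,\mb]=\sigma\mb$. For $x,y,z\in\mb$,
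$$\lb[x,y],[\rho,\sigma z]\rb=-\lb[[\rho,x],y]+[x,[\rho,y]],\sigma z\rb=0,$$
again because $[\mb,\sigma\mb]\subset\mr$. So $[\mb,\mb]\subset\uu$. This is a contradiction, since $(\mg_2,\mf{su}(3))$ is not a symmetric pair.

\emph{The three families.} In the remaining cases, $\F$ is invariant under a transitive group $L'$, whose isotropy group $K'$ and isotropy representation are as follows:
$$\begin{array}{ll}
Sp(n+1)/(Sp(n)\times U(1)), & \mf{sp}(1)/\mf u(1)\ \oplus\ \mathbb H^n,\\
SO(2n+1)/U(n), & \mf{so}(2n)/\mf u(n)\ \oplus\ \R^{2n},\\
SU(2n+1)/Sp(n), & \mf{su}(2n)/\mf{sp}(n)\ \oplus\ \mf u(2n)/\mf{su}(2n)\ \oplus\ \C^{2n}.
\end{array}$$
In each line the summands are irreducible and pairwise inequivalent, so $\V$ is a sum of some of them. The last summand generates the Lie algebra of $L'$, so by integrability it is not contained in $\V$. The other choices give exactly the fibrations $L'/K'\ra L'/H$ in (3), (4) and (5).

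Conversely, the symmetric metric makes the summands orthogonal, and is a multiple of the Killing form of $L'$ on each. In each case the horizontal summands are individually $\Ad_H$-invariant. So the metric on $\Hor$ is $\Ad_H$-invariant, and $L'/K'\ra L'/H$ is a Riemannian submersion with totally geodesic fibers~\cite[Theorem 9.80]{Be}. For (1) and (2) the converse is classical.
\end{proof}

%------------------------------------------------------------
\section{Foliations of products}
In this section, we prove Theorem~\ref{general} and Corollary~\ref{homog}. Let $Q$ be the orthogonal projection onto an integrable distribution $\V$. For $w=V+X$, with $V$ and $X$ extended as sections of $\V$ and $\V^\perp$, we have
$$\lb(\nabla_wQ)w,w\rb=2\lb\nabla_VV,X\rb-2\lb\nabla_XX,V\rb.$$
So $\V$ defines a foliation in our sense if and only if this expression vanishes, that is, if and only if $Q$ is a Killing tensor; compare~\cite[Section 7]{HMS}. The square of a Killing field is a Killing tensor, so we obtain:

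\begin{lem}\label{add}
Let $\mE$ be a foliation, and let $\mv$ be a Lie algebra of constant-length Killing fields which preserve $\mE$ and are orthogonal to it. Then $T\mE$ and $\mv$ span a foliation.\qed
\end{lem}

In the other direction, a foliation has few vertical Killing fields:

\begin{lem}\label{free}
If $\V\subset\pp$ contains no nonzero $\mk$-invariant subspace, then the Lie algebra of Killing fields tangent to $\F$ has dimension at most $\dim\V$.
\end{lem}

\begin{proof}
The space $\{V\in\V:A^V=0\}=\{V\in\V:[V,\Hor]=0\}$ is preserved by $[\V,\V]$ and annihilated by $[\Hor,\Hor]$. For $V$ in this space, $W\in\V$ and $X,X'\in\Hor$, we have $\lb R(V,W)X,X'\rb=\lb R(X,X')V,W\rb=0$. So $[[W,X],V]=[[W,V],X]=0$. Thus the space is $\mk$-invariant, and hence zero.

Let $\zeta$ be a vertical Killing field which vanishes at $o$, and let $B=(\nabla\zeta)_o$. Then $B$ takes values in $\V$, so by skew-symmetry it annihilates $\Hor$. The flow of $\zeta$ preserves $A$, so $A^{BV}=[B|_\Hor,A^V]=0$ for all $V\in\V$. Hence $B=0$ and $\zeta=0$.
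\end{proof}

Write $M=M_0\times M_1\times\cdots\times M_m$, with $M_0$ Euclidean and the other factors irreducible. By Lemma~\ref{unique}, we may assume that $\Omega$ is a product of small balls. Let $x_i$ denote a point of $M_i$, let $\pi_i$ be the projection onto $TM_i$, and let $Q_{ij}=\pi_iQ\pi_j$. The next lemma is a local relative of the product theorem for Killing tensors in~\cite{MN}.

\begin{lem}\label{blocks}
$Q_{ii}$ depends only on $x_i$, and is a Killing tensor on $M_i$. For $i\neq j$, $Q_{ij}$ depends only on $(x_i,x_j)$, and $x_i\mapsto Q_{ij}(x_i,x_j)v$ is a Killing field for each $v\in T_{x_j}M_j$.
\end{lem}

\begin{proof}
Let $\tau(u,v,w)=\lb(\nabla_uQ)v,w\rb$, which is symmetric in $v$ and $w$. We claim that
\begin{equation}\label{tau}
\tau(w,w,\pi_jw)=0\quad\text{for all }w\text{ and }j.
\end{equation}
Write $w=V+X$ and $a=A^V$, so that $(\nabla_wQ)w=aX$. This vector lies in $\im R_V$, so it is orthogonal to $\pi_jV\in\ker R_V$. It remains to show that $\lb aX,\pi_jX\rb=0$.

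Let $\Pi$ be the compression of $\pi_j$ to $\Hor$. Since $R_V$ commutes with $\pi_j$ and preserves $\Hor$, the operator $\Pi$ commutes with $a^2$. Polarizing Lemma~\ref{ident}(5) gives $R(V,X)aY+R(V,Y)aX=0$ for $X,Y\in\Hor$. Its inner product with $\pi_jV$ yields
$$\lb\Pi a^2X,aY\rb+\lb\Pi a^2Y,aX\rb=0,$$
that is, $a^2[\Pi,a]=0$. The image of $[\Pi,a]$ lies in $\im a=\im a^2$, on which $a^2$ is injective. So $[\Pi,a]=0$, and $\Pi a$ is skew. This proves Equation~\ref{tau}.

Now take $w=u+tv$ with $v\in TM_j$ and $u\perp TM_j$. Comparing powers of $t$ gives
$$\tau(u,u,v)=0,\qquad\tau(u,v,v)=-\tau(v,v,u),\qquad\tau(v,v,v)=0.$$
By the first equation, applied to the other factors, both sides of the second vanish. On vectors from three different factors, the first equation shows that $\tau$ is skew in its first two arguments. As $\tau$ is symmetric in the last two, it vanishes on such vectors. These statements are the assertions of the lemma.
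\end{proof}

We will use the following theorem of Cartan and Schouten~\cite{CS}; complete proofs are in~\cite{Wo} and~\cite{AF}.

\begin{theorem}\label{CS}
Let $\mf f$ be a vector space of constant-length Killing fields which spans the tangent spaces of a simply connected irreducible symmetric space $N$. Then either $N=S^7$, or $N$ is a compact simple Lie group and $\mf f$ consists of the left-invariant or of the right-invariant fields.
\end{theorem}

Call a foliation of $M$ \emph{special} if it is the product of a block foliation $\mE$ of positive dimension with the foliation of the remaining factors by points. Recall that local Killing fields extend to $M$, and that by analyticity they retain the property of having constant length.

\begin{prop}\label{leaf}
If the leaves of $\F$ are flat or irreducible, then $\F$ is special or is spanned by a Lie algebra of constant-length Killing fields.
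\end{prop}

\begin{proof}
Assume first that the leaves are flat. For $V,W\in\V$, we have $R(V,W)=0$, and $[A^V,A^W]=0$ by Lemma~\ref{ident}(4). By the Gauss equation for the subbundle $\V$, the connection $D$ on $\V$ is flat. A $D$-parallel vertical field $W$ has constant length, and $\nabla_{V+X}W=A^WX$, so it is Killing. These fields commute and span $\V$.

Now assume that the leaves are irreducible. By Schur's lemma, $|\pi_iV|^2=c_i|V|^2$ for all $V\in\V$, where $c_i=\tr Q_{ii}/\dim\V$. Each $c_i$ depends only on $x_i$, and $\sum c_i=1$, so the $c_i$ are constant. Also $c_0=0$, since $\V=[[\V,\V],\V]$. Let $I=\{i:c_i>0\}$. For $i\in I$, the Killing tensor $c_i^{-1}Q_{ii}$ is the orthogonal projection onto $\V_i:=\pi_i\V$. This distribution on $M_i$ is integrated by the projections of the leaves, so it defines a foliation. If $|I|=1$, the proposition follows from Theorem~\ref{irred}.

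Let $|I|\geq2$. For $i,j\in I$, the map $\phi_{ij}=(c_ic_j)^{-1/2}Q_{ij}:\V_j\ra\V_i$ sends $c_j^{-1/2}\pi_jV$ to $c_i^{-1/2}\pi_iV$ for each $V\in\V$. So it is an isometry, and $\phi_{il}\phi_{lj}=\phi_{ij}$. For $i\neq j$, Lemma~\ref{blocks} shows that
$$\mf f_{ij}(x_j):=\{\phi_{ij}(\cdot,x_j)v:v\in\V_j(x_j)\}$$
is a space of constant-length Killing fields of $M_i$ which spans $\V_i$.

Suppose that for some $i$, this space $\mf f$ is independent of $j$ and $x_j$. Then for $\xi\in\mf f$, the vector $\eta_j=\phi_{ji}(x_j,x_i)\xi(x_i)$ is independent of $x_i$, and defines a Killing field on $M_j$. With $\eta_i=\xi$, the sum $\sum_j\sqrt{c_j}\,\eta_j$ is a vertical Killing field of constant length. These fields span $\V$. Since $\V$ is irreducible and $|I|\geq2$, Lemma~\ref{free} shows that there are no other vertical Killing fields. So they form a Lie algebra, as required.

The supposition holds if $|I|\geq3$, because $\phi_{ij}=\phi_{il}\phi_{lj}$ gives $\mf f_{ij}(x_j)=\mf f_{il}(x_l)$ for all $x_j$ and $x_l$ whenever $i,j,l$ are distinct. If $|I|=2$, it holds by Lemma~\ref{free} when $\V_i\neq TM_i$. It holds by Theorem~\ref{CS} and continuity when $\V_i=TM_i$ and $M_i\neq S^7$.

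This leaves the case in which, after renumbering, $I=\{1,2\}$ and $\V$ is a distribution of rank $7$ on $M_1\times M_2=S^7\times S^7$. We disregard the other factors. Let $\kappa_1,\kappa_2$ be the curvatures of the spheres. Since $\V$ is a Lie triple system, $c_1\kappa_1=c_2\kappa_2=:\kappa$. So at $o$, $\V$ is the graph of a homothety of prescribed ratio, and is unique up to $O(7)\times O(7)$. The map $\iota=\sqrt{c_2/c_1}\,\pi_1-\sqrt{c_1/c_2}\,\pi_2$ is an isometry $\V\ra\Hor$, and Lemma~\ref{ident}(1) gives
$$(A^V)^2\iota W=-\kappa\,\iota\big(|V|^2W-\lb V,W\rb V\big).$$
Hence $V\times W:=\kappa^{-1/2}\iota^{-1}A^V\iota W$ is a vector cross product on $\V\cong\R^7$. Such a product is unique up to $O(7)$, and the stabilizer of $\V$ in $O(7)\times O(7)$ induces all of $O(\V)$. By Lemma~\ref{unique}, there is at most one such foliation up to isometry.

The fibers of $(x,y)\mapsto xy$ provide one. They are the graphs of the homotheties $x\mapsto\bar xz$, so they are totally geodesic. If the factors have radii $r_1$ and $r_2$, the derivative $(u,v)\mapsto uy+xv$ shows that the map is a Riemannian submersion onto the sphere of radius $(r_1^{-2}+r_2^{-2})^{-1/2}$. So $\F$ is special.
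\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Since $\lb R(\V,\V)\V,\Hor\rb=0$, the curvature tensor of the leaves is $D$-parallel. As $\Omega$ is simply connected, the de Rham decomposition of the leaves gives a splitting into $D$-parallel subbundles
$$\V=\V^0\oplus\V^1\oplus\cdots\oplus\V^r,$$
with $\V^0$ flat and the others irreducible. Each sum of some of the $\V^a$ is parallel along the leaves of $\F$. For a section $W$ of such a sum and any $w=V+X$ orthogonal to it, $\lb\nabla_wW,w\rb=\lb A^WX,X\rb=0$. So each such sum defines a foliation. At each point, different $\V^a$ commute in $\mg$, and hence so do their projections to any $TM_i$.

Apply Proposition~\ref{leaf} to each $\V^a$. Two special ones cannot involve the same factor $M_i$. Indeed, if one projects onto $TM_i$, then the other projects to zero. Otherwise both are proper subbundles of $TM_i$, the space $M_i$ is not a group, and their sum is a foliation of $M_i$ whose leaves have two non-flat factors. Theorem~\ref{irred} excludes this. So the special $\V^a$ are the foliations $\mE_j$ of distinct blocks.

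Each remaining $\V^a$ is spanned by a Lie algebra $\mv^a$ of constant-length Killing fields. These fields are vertical, so they preserve $\F$ and therefore every $\V^b$. For $a\neq b$, the bracket $[\mv^a,\mv^b]$ is tangent to both $\V^a$ and $\V^b$, so it vanishes. Thus $\mv=\bigoplus\mv^a$ is a Lie algebra of constant-length Killing fields. A Killing field of $M$ is a sum of Killing fields of the $M_i$, and it has constant length only if each summand does. So the projection $\mv_i$ of $\mv$ to $M_i$ is again such an algebra. We must show that it lies in the algebra $\mc$ of a suitable block.

On $M_0$, it consists of translations. Let $M_i$ be an irreducible factor which is involved in no special $\V^a$, and assume that $\mv_i\neq0$. Then $\mv_i$ spans a foliation whose leaves are locally Lie groups with bi-invariant metrics. If there is a single leaf, then $M_i\neq S^7$, and by Theorem~\ref{CS} we may take $\mv_i$ to be the left-invariant fields on a group. Otherwise, by Theorem~\ref{irred}, the foliation is a coset foliation, a Hopf fibration by $S^1$ or $S^3$, or the circle fibration in (5). By Lemma~\ref{free}, $\mv_i$ is then the Lie algebra which generates it.

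Finally, let $M_i$ be involved in a special $\V^a$. The values of $\mv_i$ commute with $\pi_i\V^a$, so $\mv_i=0$ if $\pi_i\V^a=TM_i$. Otherwise $\V^a\subset TM_i$, and by Lemma~\ref{add}, $\V^a$ and $\mv_i$ span a foliation of $M_i$. If $\mv_i\neq0$, its leaves are reducible. By Theorem~\ref{irred}, it is then the fibration of $SU(2n+2)/Sp(n+1)$ over $\CP^{2n}$. The two factors of its leaves are the fibers over $S^{4n+1}$ and the circles, so $\mv_i=\mf u(1)$ by Lemma~\ref{free}. This proves the first assertion.

The converse follows from Lemma~\ref{add}, once we know that in each block $\mc$ has the properties required there. Only $SU(2n+2)/Sp(n+1)$ needs comment. There $\mc$ is the center of $\mf s(\mf u(2n+1)\oplus\mf u(1))$. Its generator is an $SU(2n+1)$-invariant field, so it has constant length and spans the trivial isotropy summand. Its flow preserves each of the finitely many $SU(2n+1)$-invariant distributions.
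\end{proof}

\begin{proof}[Proof of Corollary~\ref{homog}]
The foliations in Theorem~\ref{general} are defined on all of $M$. Each block has a transitive group of isometries which preserves $\mE$ and commutes with $\mc$. In the order of the table, we may take the translations, the left translations, $U(n+1)$, $Sp(n+1)$, $SU(2n+1)$, $Spin(9)$, $Sp(n+1)$, $SO(2n+1)$, $Spin(8)$ acting by triality, and the full isometry group. The product of these groups preserves $\F$.

If $M$ is a Lie group with a bi-invariant metric, then every block is Euclidean or a simple group. So every $\mE_j$ is trivial and, up to isometry, every $\mc_j$ consists of left-invariant fields. Hence $\F$ is left-invariant, and is a coset foliation.
\end{proof}

%------------------------------------------------------------
\end{document}
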